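\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newcommand\C{\mathbb C}
\newcommand\Q{\mathbb Q}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\Pee{\mathbb P}
\newcommand\LL{\mathbb L}
\newcommand\OO{\mathcal O}
\newcommand\I{\mathcal I}
\newcommand\E{\mathcal E}
\DeclareMathOperator\Ext{Ext}
\DeclareMathOperator\Crit{Crit}
\DeclareMathOperator\Pic{Pic}
\DeclareMathOperator\tr{tr}
\DeclareMathOperator\ch{ch}
\DeclareMathOperator\rk{rank}

\numberwithin{equation}{section}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Lemma}[equation]{Lemma}
\newenvironment{Proof}{\noindent\emph{Proof.}}{\hfill$\square$\medskip}

\title{Bundles with prescribed obstructions\\ on a Calabi-Yau 3-fold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}\noindent
Moduli spaces of stable bundles on a Calabi-Yau 3-fold are locally critical loci, and Thomas found a 3-fold on which the thickened point $\Crit(x^3+y^3)$ is a component. We show that on every projective Calabi-Yau 3-fold, every germ of a critical locus defined over the algebraic closure of its field of moduli is the germ of a moduli space of slope-stable bundles. The germ is obtained exactly, with no extra smooth factor. This determines all the thickened points that occur as components.
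\end{abstract}

\section{Introduction}

Calabi-Yau manifolds and their smooth special Lagrangian cycles have unobstructed deformations, and mirror symmetry once suggested the same for stable bundles with indivisible Chern class. Thomas [Th] disproved this. On a particular $(3,3)$ divisor in $\Pee^2\times\Pee^2$ he constructed such a bundle whose component of the moduli space is $\mathrm{Spec}\,\C[x,y]/(x^2,y^2)$. More recently Wan [Wa] found an obstructed polystable tangent bundle, and Zhang [Zh] showed that every strict projective Calabi-Yau manifold of dimension at least 3 carries a simple bundle for which the deformations of the pair are obstructed.

The general constraint is that these moduli spaces are locally critical loci [JS, BBJ], so one can ask which critical loci appear. Universality results in the style of Vakil's Murphy's law [Va] identify a singularity with its product by a smooth space. They therefore say nothing about isolated points such as Thomas's. Here we find the germs themselves.

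Let $X$ be any smooth complex projective 3-fold with $K_X\cong\OO_X$ and $H^1(\OO_X)=0$. Since $H^0(T_X)=0$, a polarisation makes $X$ a point of a Deligne-Mumford moduli stack over $\overline\Q$. Let $k\subset\C$ be the algebraic closure of the residue field of this point. It is the smallest algebraically closed field of definition of $X$, and always contains $\overline\Q$.

\begin{Theorem}\label{thm}
Let $H$ be an ample class on $X$, and let $f$ be a polynomial over $k$, in any number of variables, with a critical point at $0$. There is a holomorphic vector bundle $A$ on $X$ such that
\begin{itemize}
\item $(\rk A,c_1(A))\in\Z\oplus H^2(X,\Z)$ is indivisible,
\item $A$ is slope-stable with respect to $H$, and
\item the analytic germ of the moduli space at $A$ is isomorphic to $(\Crit f,0)$.
\end{itemize}
Conversely, the germ of a moduli space of stable bundles on $X$ at any $k$-point has this form. In particular a thickened point $\mathrm{Spec}\,R$ is a connected component of such a moduli space if and only if $R$ is the Milnor algebra $\C[[x]]/(\partial f/\partial x_i)$ of an isolated critical point defined over $k$.
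\end{Theorem}

So Thomas's thickened point, and $\mathrm{Spec}\,\C[x]/(x^\mu)$ for every $\mu\ge1$, are components on every Calabi-Yau 3-fold.

The converse is essentially known. By [BBJ, Corollary 5.19], near a $k$-point the moduli space is the critical locus of a regular function on a smooth $k$-variety. Writing that variety locally as a transverse intersection in affine space and adding Lagrange multipliers turns the function into a polynomial. Isolated points of a $k$-scheme are $k$-points, so the last assertion follows from the others.

The existence of $A$ takes three steps. First, the comparison of $K$-theory with cyclic homology [CHSW, CHW] gives a family of complexes over $\Crit f$ which detects all the obstructions of $\Crit f$. Next we remove its unwanted deformations using von Staudt's constructions, as in the universality theorems of Mn\"ev, Kapovich-Millson and Vakil [KM, Va]. This leaves a large smooth factor. The main step removes that factor by gluing on a rigid line bundle supported on a surface. It rests on the Green-Voisin density argument for Noether-Lefschetz loci [Vo1, Vo2], which we extend to a surface relative to a curve. A spherical twist then produces the bundle.

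In one respect Thomas's example remains stronger: it has rank 2 and $c_1=0$. Our bundles have large rank and $c_1\ne0$, and we do not know whether the theorem holds with rank 2, or with $c_1=0$. When $X$ has Picard rank at least 2, as his does, we can arrange degree zero for a K\"ahler class near $H$; see the final remark.

\section{Families and cones}

We may assume that $H=c_1(\OO(1))$ is primitive modulo torsion. Note that $H^1(\OO(n))=0=H^2(\OO(n))$ for all $n$. Fix a generator $\eta$ of $H^3(\OO_X)$, defined over $k$.

A \emph{family} is a perfect complex $\E$ on $X\times Y$, for instance a flat family of sheaves. Here $Y$ is affine of finite type with a base point $y$, and we freely replace it by an \'etale neighbourhood of $y$. Let $E$ be the fibre at $y$ and $\LL_Y$ the cotangent complex. The Atiyah class $\mathrm{At}\in\Ext^1(\E,\E\otimes\LL_Y)$ induces maps
$$
\kappa\colon T^i_Y:=\Ext^i(\LL_Y,\C_y)\to\Ext^{i+1}(E,E).
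$$
On $T_Y=T^0_Y$ this is the Kodaira-Spencer map, and we call the family \emph{complete} if it is onto. On $T^1_Y$ it takes the obstruction to extending a map to $Y$ over a small extension of Artin rings to the obstruction to extending the induced sheaf [Il, Chapter IV]. Put
$$
w(\E)=\tfrac12\tr\mathrm{At}^2\ \in\ H^2\big(X\times Y,\textstyle\bigwedge^2\LL_Y\big)=\eta\otimes H^{-1}\big(\bigwedge^2\LL_Y\big).
$$
This is the 2-form underlying the shifted symplectic structure of [PTVV]. It is additive on exact triangles, commutes with base change, is unchanged by twisting with a line bundle on $X$, and vanishes if $Y$ is smooth. By definition
\begin{equation}\label{pair}
w(\E)(\xi,o)=\pm\tr\big(\kappa(\xi)\kappa(o)\big),\qquad \xi\in T_Y,\ o\in T^1_Y.
\end{equation}

If a relation $\sum a_i\partial_if=0$ holds near $0$ with $a(0)\ne0$, then $f$ is invariant under a nonvanishing vector field. Its critical germ is then $(\C,0)$ times that of its restriction to a coordinate hyperplane. Repeating this, it is enough to realise
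$$
Z\times\C^s,\qquad Z=\Crit f,\quad s\ge0,
$$
when the $\partial_if$ minimally generate their ideal at $0$. We normalise $f(0)=0$ and keep only the connected component of $Z$ containing $0$, so that $f$ is nilpotent on $Z$.

A free dg resolution of $\OO_Z$ begins with the $x_i$ and with generators $y_i$ of degree $-1$ whose differentials are the $\partial_if$. This gives the class
$$
w_f=\sum dy_i\wedge dx_i\ \in\ H^{-1}\big(\textstyle\bigwedge^2\LL_Z\big).
$$
By minimality, $T_Z$ and $T^1_Z$ are the kernel and cokernel of the Hessian of $f$ at $0$, so $w_f$ pairs them perfectly. An \emph{$f$-family} is a family with a smooth map $(Y,y)\to(Z,0)$ such that $w(\E)$ is a nonzero constant times the pullback of $w_f$.

\begin{Lemma}\label{versal}
The kernel of the Kodaira-Spencer map of an $f$-family lies in $T_{Y/Z}$. A flat $f$-family of sheaves whose Kodaira-Spencer map is bijective is miniversal.
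\end{Lemma}

\begin{Proof}
By smoothness $T_Y\to T_Z$ is onto and $T^1_Y=T^1_Z$. So (\ref{pair}) gives the first claim, and shows that $\kappa$ is injective on $T^1_Y$. A map of deformation functors which is onto on tangent spaces and injective on obstruction spaces is smooth.
\end{Proof}

In particular a complete $f$-family of sheaves becomes a miniversal $f$-family on cutting $Y$ by hypersurfaces transverse to the kernel. We will build complete families by taking cones.

\begin{Lemma}\label{cone}
Let $\alpha\colon E\to K$ be a map of perfect complexes on $X$. Suppose that the map
$$
\Ext^1(E,E)\oplus\Ext^1(K,K)\to\Ext^1(E,K)
$$
given by composition with $\alpha$ is onto. Then every first order deformation of the cone $G$ of $\alpha$ is the cone of a first order deformation of $(E,K,\alpha)$.
\end{Lemma}

\begin{Proof}
Given $\gamma\in\Ext^1(G,G)$, let $\beta$ be the composite $K\to G\xrightarrow{\gamma}G[1]\to E[2]$. Then $\alpha\beta=0=\beta\alpha$. So under Serre duality $\beta$ annihilates the image of the displayed map, whence $\beta=0$. Using injective resolutions, this says that $\gamma$ is represented by a cocycle preserving the subcomplex $K\subset G$. The differential $d+\epsilon\gamma$ then exhibits the deformation as a cone.
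\end{Proof}

\begin{Lemma}\label{curve}
From any $f$-family one obtains an $f$-family of ideal sheaves of smooth connected curves $C\subset X$, of genus as large as we like, with $H^1(T_X\otimes\I_C)=0$. The construction preserves completeness, and can be done over $k$.
\end{Lemma}

\begin{Proof}
Suppose $\E$ has Tor-amplitude in $[i_0,i]$ with $i_0<i$. For $n,N\gg0$ choose a map $\OO(-n)^N[-i]\to E$ which is onto on the $i$th cohomology sheaf. Its cone has amplitude in $[i_0,i-1]$. The derived pushforward of $\E(n)$ to $Y$ is locally a complex of vector bundles in degrees $\le i$. The total space of $N$ copies of its last term is smooth over $Y$, and parametrises all deformations of our map. So the cones form an $f$-family. Since $H^{i+1}(E(n))=0$, Lemma \ref{cone} shows that it is complete if $\E$ is. Repeating and shifting, we may assume that $\E$ is a vector bundle of rank $r\ge2$.

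Now do the same with a general map $\OO(-n)^{r-1}\to E$, for $n\gg0$. By Bertini it degenerates along a smooth curve $C$, giving
$$
0\to\OO(-n)^{r-1}\otimes L^{-1}\to E\otimes L^{-1}\to\I_C\to0,\qquad L=(\det E)((r-1)n).
$$
The line bundle $L$ is constant in the family because $H^1(\OO_X)=0$. Serre duality and Serre vanishing give $H^1(\I_C)=0=H^1(T_X\otimes\I_C)$. Finally $g(C)-1=\chi(\I_C)$ grows like $r(r-1)(2r-1)H^3n^3/6$.
\end{Proof}

\section{A family over the critical locus}

In this section we work over $k$. For a $k$-scheme $W$ of finite type and $F=\Q$ or $k$, write
$$
D(W/F)=R\Gamma\big(W,\ \OO_W\xrightarrow{\,d\,}\LL_{W/F}\big)
$$
for the truncated derived de Rham complex. We recall some standard facts about the Hodge decomposition of cyclic and Hochschild homology over $\Q$ [Lo, Chapters 4, 5 and 8]. The weight 1 part of $HC_{-1}(W)$ is $H^3D(W/\Q)$, and the weight 2 part of $HH_0(W)$ is $H^2(W,\bigwedge^2\LL_{W/\Q})$. Up to nonzero constants, Connes' operator $B$ between them is induced by $d$, and the weight 2 part of the Dennis trace $K_0(W)\to HH_0(W)$ is $\frac12\tr\mathrm{At}^2$. (For quasi-projective $W$ the last statement reduces to the smooth case, since every vector bundle is pulled back from a smooth variety.)

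For a theory $P$, let $\mathcal F_P$ be the homotopy fibre of the map from $P$ to its cdh-hypercohomology. Theorem 1.6 of [CHW] says that the Chern character to negative cyclic homology and the operator $B$ induce equivalences
$$
\mathcal F_K(W)\xrightarrow{\ \sim\ }\mathcal F_{HN}(W)\xleftarrow{\ \sim\ }\mathcal F_{HC}(W)[1],
$$
with cyclic homology taken over $\Q$. A class $\gamma\in H^3D(W/\Q)$ which vanishes in cdh cohomology therefore lifts to $\pi_0\mathcal F_K(W)$. Its image in $K_0(W)$ is the class of a perfect complex whose $\frac12\tr\mathrm{At}^2$ is $d\gamma$, up to a nonzero constant.

\begin{Lemma}\label{exist}
There is an $f$-family with base $Z$, defined over $k$.
\end{Lemma}

\begin{Proof}
By the definition of $k$, the Kodaira-Spencer map $\mathrm{Der}(k)\to H^1(T_X)$ is injective. Its Serre dual is the coboundary $H^2(\Omega^1_{X/k})\to\Omega^1_{k/\Q}\otimes H^3(\OO_X)$ of
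$$
0\to\Omega^1_{k/\Q}\otimes\OO_X\to\Omega^1_{X/\Q}\to\Omega^1_{X/k}\to0.
$$
Since also $H^3(\Omega^1_{X/k})=H^0(T_X)^*=0$, we get $H^3(\Omega^1_{X/\Q})=0$. Represent $\eta$ by a \v Cech cocycle on an affine cover, and let $db_j$ be a basis of $\Omega^1_{k/\Q}$. There are then \v Cech 2-cochains $\theta,\theta_j$ of $\Omega^1_{X/\Q}$ with coboundaries $d\eta$ and $\eta\,db_j$.

Let $W$ be an affine $k$-scheme and $R$ a functorial free resolution of its ring of functions. The complex $D(W/k)$ is quasi-isomorphic to
$$
R\oplus(R\otimes\Omega^1_{k/\Q})\to\Omega^1_{R/\Q},\qquad(g,\rho)\mapsto dg-\rho.
$$
With the usual signs, the formulae
$$
\Big(g,\sum\rho_j\,db_j\Big)\mapsto g\eta+g\theta+\sum\rho_j\theta_j,\qquad\quad \Omega^1_{R/\Q}\ni\alpha\mapsto\eta\alpha
$$
define a chain map to the \v Cech complex of $X\times W$, since the total differential of the first expression is $\eta(dg-\rho)$. So we have a map
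\begin{equation}\label{nat}
D(W/k)[-3]\to D(X\times W/\Q),
\end{equation}
natural in $W$. On passing to forms relative to $X$ it becomes multiplication by $\eta$.

Since $df$ is the differential of $\sum y_i\,dx_i$ in the resolution of $\OO_Z$, the pair $(f,\sum y_i\,dx_i)$ defines a class $\sigma\in H^0D(Z/k)$ with $d\sigma=\pm w_f$. Schemes are smooth locally in the cdh topology, so the cdh version of $H^0D(Z/k)$ is a subgroup of $H^0_{\rm cdh}(Z,\OO)$. As $f$ is nilpotent, $\sigma$ vanishes there.

Let $\gamma$ be the image of $\sigma$ under (\ref{nat}). The cdh-hypercohomology of $X\times W$ satisfies cdh descent in $W$, so the map to it from $D(W/k)[-3]$ factors through the cdh-hypercohomology of $W$. Thus $\gamma$ vanishes in cdh cohomology, and gives a perfect complex $\E$ on $X\times Z$ as above. Projecting $d\gamma$ to forms relative to $X$ shows that $w(\E)$ is a nonzero multiple of $\eta\otimes w_f$.
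\end{Proof}

\section{A complete family}

By Lemmas \ref{exist} and \ref{curve}, after restricting to a local section of the base, we have an $f$-family of smooth curves over $Z$, defined over $k$. Its central curve $C$ has genus at least 2, and may have many more deformations than $Z$ provides. We will remove these by Brill-Noether conditions.

Since $H^1(T_X\otimes\I_C)=0$, the sequence $0\to T_X\otimes\I_C\to T_X(-\log C)\to T_C\to0$, together with $H^0(T_X)=0$, gives injections
\begin{equation}\label{inj}
H^0(\nu_{C/X})\hookrightarrow H^1(T_X(-\log C))\hookrightarrow H^1(T_C),
\end{equation}
where $\nu$ denotes a normal bundle. So to first order the abstract curve determines the pair $(X,C)$.

Spread out $X$, $Z$ and the family of curves over a smooth $\overline\Q$-variety $B$ whose function field has algebraic closure $k$. We get a $\overline\Q$-scheme $\mathcal Z\to B$ carrying a family of pairs. Its fibre over the point $b\in B(\C)$ given by $k\subset\C$ is $Z$, and $T_bB\to H^1(T_X)$ is injective. We now return to working over $\C$.

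Embed $C$ in $\Pee^r$, $r\ge3$, by the complete linear system of a line bundle $N$ with $H^1(N)=0$. Choose general points $q_1,\dots,q_l\in C$, with $l\ge r+2$ so large that no nonzero section of $\nu_{C/\Pee^r}$ vanishes at all of them. For any base $W$ of a family of curves containing $C$, let $W^+$ parametrise a curve of the family, such an embedding, and $l$ points. It is smooth over $W$ and maps to $(\Pee^r)^l$. We apply this to $Z$, to $\mathcal Z$, and to the Hilbert scheme $\mathcal H$ of $X$, always working near the chosen point.

\begin{Lemma}\label{staudt}
There are further points $q_{l+1},\dots,q_{l'}$ and hyperplanes $\lambda_1,\dots,\lambda_t$ in $\Pee^r$, and a set $J$ of pairs $(i,j)$ with $\lambda_i(q_j)=0$, with the following properties. The equations indexed by $J$ have independent differentials on
$$
M=\mathcal H^+\times(\Pee^r)^{l'-l}\times(\Pee^{r*})^t.
$$
Moreover $Z^+\to\mathcal H^+$ lifts to a map from $Z^+$ to their zero scheme $M_J$ which is onto on tangent spaces.
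\end{Lemma}

\begin{Proof}
We first describe $\mathcal Z^+$ by incidence conditions. Locally $\mathcal Z^+=PGL_{r+1}\times W$, where $W$ is the locus on which $q_1,\dots,q_{r+2}$ are the standard frame $e_0,\dots,e_r,(1:\dots:1)$. The other $q_j$ lie in the chart $z_0=1$. We may take $W$ affine and defined over a number field. Regarding it as a scheme over $\Q$ does not change its complex germ. It can then be presented by equations $u+v=u'$ and $uv=u'$ among the constants $0,1$ and finitely many variables, which include the coordinates of the $q_j$.

Represent a variable $u$ by a point $(1:u:\dots:u)$ of the diagonal line, which is an intersection of hyperplanes spanned by points of the frame. The hyperplane $z_i=u$ is spanned by this point and the $e_j$ with $j\ne0,i$. Intersecting such hyperplanes constructs any affine point whose coordinates are variables or constants, and in particular the $q_j$. Now $u+v=u'$ says that $(u,v,u',0,\dots)$ lies on the span of
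$$
e_0,\ (1,0,1,0,\dots),\ (0,1,1,0,\dots),\ e_4,\dots,e_r,
$$
while $uv=u'$ says that $(u,u',0,\dots)$ lies on the span of $e_0,(1,v,0,\dots),e_3,\dots,e_r$. Each span or intersection used is of $r$ elements which are independent for all values of the variables. So the germ of $\mathcal Z^+$ is isomorphic, over $(\Pee^r)^l$, to a subscheme of $(\Pee^r)^{l'}\times(\Pee^{r*})^t$ defined by incidences.

These incidences cut out $\mathcal H^+\times_{(\Pee^r)^l}\mathcal Z^+$ in $M$, and $Z^+$ maps to it diagonally. Let $(\xi,\xi')$ be a tangent vector to this fibre product. By the choice of the $q_j$, both $\xi$ and $\xi'$ give the same deformation of the pointed curve in $\Pee^r$. By (\ref{inj}) they give the same deformation of $(X,C)$. So $\xi'$ does not deform $X$, and is therefore tangent to $Z^+$. Its image in $T_{\mathcal H^+}$ is $\xi$, by (\ref{inj}) and $H^0(T_C)=0$. Thus the diagonal map is onto on tangent spaces. Finally, let $J$ be a maximal set of the incidences with independent differentials on $M$. Discarding the others does not change the tangent space.
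\end{Proof}

We now realise these equations by a sheaf on a nodal curve. For $j\le l$ put $Q_j=\{q_j\}$. For $j>l$ let $Q_j$ consist of $r+1$ general points of $C$, so that $q_j$ is a linear combination of them with nonzero coefficients. Let $D_j\subset X$ be a general complete intersection curve of large degree through $Q_j$. For each $i\le t$ choose two general points on every $D_j$ with $(i,j)\notin J$, and let $D'_i$ be a general complete intersection curve of large degree through these points.

All the curves are smooth and connected. They meet only at the prescribed points, which are nodes of their union. Complete intersection curves in $X$ are unobstructed, since the vanishing of $H^1(\OO(n))$ and $H^2(\OO(n))$ shows that all their normal vector fields come from varying the two equations. As the degrees are large, these vector fields take arbitrary values at the points through which the curve was chosen.

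Choose general line bundles $L_j$ on $D_j$ and $L'_i$ on $D'_i$ with $\chi(L_j)=-1$ and $\chi(L'_i)=1$. Their only nonzero cohomology groups are $H^1(L_j)=\C$ and $H^0(L'_i)=\C$, and the nonzero sections of $K_{D_j}\otimes L_j^{-1}$ and $L'_i$ do not vanish at the nodes. Consider extensions of sheaves on $X$,
\begin{equation}\label{F}
0\to\bigoplus_jL_j\to F\to N\oplus\bigoplus_iL'_i\to0.
\end{equation}
Near a node $x$, deformations of the two branches have the form $\{z_2=z_3=0\}$ and $\{z_1=0,\,z_3=\tau_x\}$. The Koszul resolution computes $R\mathrm{Hom}$ between them as multiplication by $\tau_x$, from degree 1 to degree 2. So (\ref{F}) is given by one constant $c_x$ for each node, and the obstruction to deforming it is $(c_x\tau_x)_x\in\Ext^2=\bigoplus_x\C$.

We take all $c_x\ne0$. Moving first the $D_j$ and then the $D'_i$ varies the $\tau_x$ independently. So by Lemma \ref{cone} every first order deformation of $F$ is again of the form (\ref{F}), with all nodes preserved. We therefore get a complete family of sheaves $F$, over a base $\mathcal F$, by choosing in turn: a curve in $\mathcal H$ with a line bundle $N$ and a basis of $H^0(N)$; the sets $Q_j$; the curves $D_j$ through them; the points on the $D_j$; the curves $D'_i$; the line bundles $L_j,L'_i$; and the $c_x$. Each choice is smooth over the preceding ones.

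Trivialise the lines $H^1(L_j)$ and $H^0(L'_i)$ over $\mathcal F$. Then $R\Gamma(F)$ is the coboundary map $H^0(N)\oplus\C^t\to\C^{l'}$ of (\ref{F}). Let $s_i$ be the sum of $\lambda_i\in H^0(N)$ and the $i$th basis vector of $\C^t$. With suitable trivialisations at the nodes, the $s_i$ are sections of $F$ exactly when
\begin{equation}\label{eqs}
\sum_{x\in Q_j}c_x\lambda_i(x)+\sum_{x\in D_j\cap D'_i}c_x=0\qquad\text{for all }i,j.
\end{equation}
Setting $q_j=[\sum_{x\in Q_j}c_x\,\mathrm{ev}_x]\in\Pee^r$ defines a smooth map $\mathcal F\times H^0(N)^t\to M$. For $(i,j)\in J$ the second sum in (\ref{eqs}) is empty, so the equation is $\lambda_i(q_j)=0$. For $(i,j)\notin J$ it determines one of two constants which occur nowhere else, and it has a solution with both of them nonzero. So the equations (\ref{eqs}) have a solution over the base point of $M_J$, their differentials there are independent, and their zero scheme $Y_J$ is smooth over $M_J$.

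\begin{Lemma}\label{complete}
The cones of $(s_i)\colon\OO^t\to F$ form a complete $f$-family over $Y_J\times_{M_J}Z^+$.
\end{Lemma}

\begin{Proof}
The independence of the equations (\ref{eqs}) implies that $\Ext^1(F,F)\to H^1(F)^t$ is onto. By Lemma \ref{cone}, every first order deformation of the cone comes from one of $(F,s_i)$. After an automorphism of $\OO^t$, this is a tangent vector to $Y_J$. It lifts to the fibre product by Lemma \ref{staudt}, so the family is complete.

The base is smooth over $Z$. The families $\OO,L_j,L'_i$ are pulled back from smooth bases, so they do not contribute to $w$. \'Etale locally on the base, $N$ has a section vanishing on disjoint moving points. Their structure sheaves are pulled back from the smooth base $X$. Hence $w$ of the cone equals $w(N)=w(\OO_C)=-w(\I_C)$.
\end{Proof}

\section{A rigid surface}

Lemmas \ref{complete}, \ref{curve} and \ref{versal} give a miniversal $f$-family of ideal sheaves of smooth connected curves. Call the new central curve $C$ again; we may assume $g(C)>s+3$. The base has some relative dimension $c_0$ over $Z$, which we do not control. We now pass to sheaves on surfaces, where the relative dimension can be cut down to $s$.

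We use Voisin's result [Vo2, Proposition 2] in the following form. There is an integer $a_0$ such that, for all large multiples $a$ of $a_0$, a general $S\in|\OO(a)|$ carries a class in $H^{1,1}(S)$ for which contraction with the Kodaira-Spencer class,
\begin{equation}\label{voisin}
H^0(\OO_S(a))\to H^2(\OO_S),
\end{equation}
is onto. Since $K_S=\OO_S(a)$, it is then bijective. The condition is Zariski open and $H$ contributes zero, so the class can be taken real and primitive.

Let $e$ be a large prime and $T\in|\OO(e)|$ a smooth surface containing $C$. Put
$$
E=\OO_T(-C)=\mathrm{coker}\,(\OO(-e)\to\I_C).
$$
Varying $C$ and $T$ gives an $f$-family over a base $Y$, which is complete by Lemma \ref{cone} since $H^1(\I_C(e))=0$. As $\nu_{C/T}$ has negative degree, the map $T_Y\to H^0(\OO_T(e))$ recording the motion of the support is injective. So the Kodaira-Spencer map is bijective. By semicontinuity both statements hold at nearby points of the smooth fibre $P$ of $Y$ over $0\in Z$.

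The number of parameters to be removed is $m=\dim P-s$, where $\dim P=c_0+h^0(\I_C(e))-1$. Riemann-Roch gives
$$
m-1\equiv c_0+g(C)-s-3\pmod e.
$$
So for large $e$ we have $m\ge2$, and $e$ divides none of $2a_0$, $m-1$, $\deg C$. Fix an $m$-dimensional polydisc $P'\subset P$ centred at the base point, and choose $a\gg e$ with
\begin{equation}\label{cong}
2a_0(m-1)\mid a,\qquad a\deg C\equiv1-m\pmod e.
\end{equation}
Let $U\subset|\OO(a)|$ be the set of smooth surfaces $S$ transverse to $T$. The curve $\Gamma=S\cap T$ has genus $g=1+ae(a+e)H^3/2$. For a line bundle $K$ on $S$ we have, also in families,
\begin{equation}\label{rhom}
R\mathrm{Hom}_X(E,K)=R\Gamma\big(\Gamma,\,K\otimes E^{-1}(e)\big)[-1].
\end{equation}
We want a rigid $K$ for which the line bundle on the right is $\OO_\Gamma(D)$, with $D$ effective of degree $g-m$. Keeping its section will impose $m$ conditions on $E$.

This is a problem of extending line bundles from $\Gamma$ to $S$. Let $\Pi=\mathbb H^2(S,\Z_S\to\OO_\Gamma)$ be the group of topological line bundles on $S$ with a holomorphic structure along $\Gamma$. Put
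$$
\Lambda=H^2(S,\Gamma;\Z),\qquad V=H^2(\OO_S(-\Gamma)).
$$
Comparison with the complexes $\Z_\Gamma\to\OO_\Gamma$ and $\Z_S\to\OO_S$ gives exact sequences
\begin{equation}\label{seq}
0\to\Lambda\to\Pi\to\Pic\Gamma,\qquad\quad\Pic S\to\Pi\xrightarrow{\ \Phi\ }V.
\end{equation}
The first map is injective because $H^0(\OO_\Gamma^*)$ is divisible and $\Lambda$ is finitely generated. A line bundle on $\Gamma$ lifts to $\Pi$ exactly when its first Chern class extends to $S$. By the Lefschetz theorem and the primitivity of $H$, this means that $e$ divides its degree.

All of this also holds for families of pairs $(S,\Gamma)$ over a polydisc or over $\mathrm{Spec}\,\C[\epsilon]/(\epsilon^2)$. As $S$ and $p\in P'$ vary, with $\Gamma=S\cap T_p$, the groups $\Lambda$ form a local system and the spaces $V$ form a holomorphic vector bundle. By linearity each $\lambda\in\Lambda_\R$ gives a local holomorphic section $\Phi_\lambda$ of $V$. We ignore signs and factors of $2\pi i$. Then $\Phi$ maps the first of the following sequences to the second:
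$$
\begin{array}{c}
0\to H^1(\Gamma,\R)\to\Lambda_\R\to H^2(S,\R)_{\rm prim}\to0,\\[3pt]
0\to H^1(\OO_\Gamma)\to V\to H^2(\OO_S)\to0.
\end{array}
$$
By Hodge theory $\Lambda_\R\to V$ is onto, and its kernel $\mathcal R_S$ maps isomorphically to $H^{1,1}(S,\R)_{\rm prim}$.

\begin{Lemma}\label{lambda}
There exist $S\in U$ and $\lambda\in\mathcal R_S$ such that
\begin{enumerate}
\item[(i)] $d\Phi_\lambda$ induces an isomorphism $T_U\to H^2(\OO_S)$,
\item[(ii)] $d\Phi_\lambda\colon T_{P'}\to H^1(\OO_\Gamma)$ is injective, and
\item[(iii)] $\lambda$ lies in no rational hyperplane of $\Lambda_\R$.
\end{enumerate}
\end{Lemma}

\begin{Proof}
Over the universal cover of $U$, the spaces $\mathcal R_S$ form a connected real analytic manifold. The conditions fail on countably many real analytic subsets, so it is enough to show that each subset is proper. For (i), Griffiths' formula identifies the map with (\ref{voisin}), and Voisin's result applies.

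For (ii) we use a special surface. Let $t$ be the equation of $T$. Choose general $u,v\in H^0(\OO(c))$ and $w\in H^0(\OO(c-e))$, for a fixed $c\gg e$. The curves
$$
R=\{v=u=0\},\qquad R'=\{v=u+tw=0\}
$$
both meet $T$ transversely in the same finite set $\Delta$, on which $w\ne0$. For $a\gg c$ and general sections $b_1,b_2$ of the appropriate degrees, the surface
$$
S=\{b_1v+b_2u(u+tw)=0\}
$$
lies in $U$. This follows from Bertini, because $b_1,b_2$ have no common zero on $R\cup R'$ and $b_1\ne0$ on $R\cap R'\supset\Delta$. Also $u$ is a local coordinate on $\Gamma$ at each point of $\Delta$. As $a$ is large, $\Delta$ imposes independent conditions on $K_\Gamma=\OO_\Gamma(a+e)$, so
\begin{equation}\label{delta}
h^0(\OO_\Gamma(\Delta))=1.
\end{equation}

The line bundle $L=\OO_S(R-R')$ is trivial on $\Gamma$. By (\ref{seq}) its class in $\Pi$ is an element $\lambda\in\Lambda$ with $\Phi_\lambda=0$. In any deformation of $(S,\Gamma,L)$, the class $[L]-\lambda$ is topologically trivial on $S$ and so comes from $H^1(\OO_\Gamma)$. Applying $\Phi$ shows that $\Phi_\lambda\in H^1(\OO_\Gamma)$ is a logarithm of $L|_\Gamma$.

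Now deform $T$ to $\{t+\epsilon\tau=0\}$. Then $R$ and $R'$ cut the divisors $u=0$ and $u=\epsilon\tau w$ on the deformed curve, near $\Delta$. So $d\Phi_\lambda(\tau)$ is the image in $H^1(\OO_\Gamma)$ of the principal parts $\tau w/u$ at $\Delta$. By (\ref{delta}) it vanishes only if $\tau|_\Delta=0$. Since $c>e$, the Koszul resolution of $\Delta\subset T$ shows that this forces $\tau=0$ in $H^0(\OO_T(e))$. This proves (ii) for this $(S,\lambda)$.

For (iii), let $\Sigma\subset\Lambda_\R$ be the span of all parallel transports of all the $\mathcal R_S$. We must show that $\Sigma=\Lambda_\R$. Take a class satisfying (i). By the implicit function theorem, every nearby class in $H^2(S,\R)_{\rm prim}$ becomes of type $(1,1)$ on a nearby surface. So $\Sigma$ maps onto $H^2(S,\R)_{\rm prim}$. A general pencil in $|\OO(a)|$ cuts a Lefschetz pencil on $T$, and $H^1(T,\R)=0$, so the monodromy on $H^1(\Gamma,\R)$ is irreducible [Vo3, \S3.2]. It remains to rule out $\Sigma\cap H^1(\Gamma,\R)=0$.

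Suppose this intersection is zero. In the equations of $R'$ and $S$ above, replace $u+tw$ by $u+tw+zu'$, with $u'$ general and $z\in\C$ small. The line bundle $L$ deforms with $S$. So the image of $\lambda$ in $H^2(S_z,\R)$ lifts to $\mathcal R_{S_z}$, and by our supposition this lift is $\lambda$ itself. Thus $\Phi_\lambda=0$ for all small $z$, and $\Delta=R\cap T$ is linearly equivalent on $\Gamma_z$ to the different divisor $R'_z\cap T$. This contradicts (\ref{delta}), which holds on $\Gamma_z$ too.
\end{Proof}

In particular $m\le g$. We now approximate a large multiple of $\lambda$ by an integral class, with a prescribed error.

\begin{Lemma}\label{rigid}
There exist $p\in P'$, a smooth $S\in|\OO(a)|$ transverse to $T_p$, and a line bundle $K$ on $S$ such that
$$
\Ext^1_X(K,K)=0,\qquad\Ext^1_X(E_p,K)=\C\sigma,\qquad\Ext^2_X(E_p,K)\cong\C^m,
$$
and composition with $\sigma$ maps $T_pP'\subset\Ext^1_X(E_p,E_p)$ isomorphically to $\Ext^2_X(E_p,K)$.
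\end{Lemma}

\begin{Proof}
Start from $(S,\lambda)$ as in Lemma \ref{lambda}, and let $x$ be local coordinates on $U\times P'$ centred there. Let $D_0$ consist of $g-m$ general points of $\Gamma$. The canonical image of $\Gamma$ spans its projective space. So the Abel-Jacobi differential $H^0(\OO_{D_0}(D_0))\to H^1(\OO_\Gamma)$ is injective, with image complementary to $d\Phi_\lambda(T_{P'})$. For $x$ near $0$ and divisors $D\subset\Gamma_x$ near $D_0$, we therefore have $h^0(\OO(D))=1$ and $h^1(\OO(D))=m$.

Over a polydisc of such pairs $(x,D)$ consider the line bundles
$$
Q=\OO_{\Gamma_x}(D)\otimes E_p(-e).
$$
Their degree $g-m-a\deg C-ae^2H^3$ is divisible by $e$, by (\ref{cong}). So $Q$ lifts to a family $\widetilde Q$ in $\Pi$, giving a holomorphic section $\varphi(x,D)=\Phi(\widetilde Q)$ of $V$. Its derivative in $D$ is the Abel-Jacobi differential.

Choose $\beta\in\Lambda_\R$ with $\Phi_\beta(0)=-\varphi(0,D_0)$. By (iii) and Kronecker's theorem there are real numbers $t_n\to\infty$ and classes $\ell_n\in\Lambda$ with $\ell_n-t_n\lambda\to\beta$. Trivialise $V$ near $x=0$. Since $\Phi_\lambda(0)=0$, we have
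$$
\Phi_{\ell_n}(x/t_n)+\varphi(x/t_n,D)\ \longrightarrow\ d\Phi_\lambda(x)+\varphi(0,D)-\varphi(0,D_0),
$$
uniformly near $(0,D_0)$. The limit vanishes at $(0,D_0)$, and its derivative there is invertible by (i), (ii) and the choice of $D_0$. All the maps are holomorphic. So for large $n$, the section $\Phi(\widetilde Q+\ell_n)$ has a zero near $(0,D_0)$ at which its derivative is invertible.

Call this zero $(S,p,D)$. By (\ref{seq}), $\widetilde Q+\ell_n$ is there the class of a line bundle $K$ on $S$ with $K|_\Gamma\cong Q$. By (\ref{rhom}) the groups $\Ext^i(E_p,K)=H^{i-1}(\OO_\Gamma(D))$ are as claimed. Composition with $\sigma$ gives a map
$$
T_pP'\oplus\Ext^1(K,K)\to\Ext^2(E_p,K)\cong\C^m,
$$
and since $\dim P'=m$ it is enough to prove that this is injective.

An element of the kernel gives first order deformations $E_\epsilon,K_\epsilon$ to which $\sigma$ extends. Being locally cyclic, $K_\epsilon$ is a line bundle on a deformation $S_\epsilon$ of $S$. The extension of $\sigma$ vanishes on a divisor $D_\epsilon$. This defines a tangent vector to our polydisc, along which $K_\epsilon$ restricts to $Q$. By (\ref{seq}) the classes $[K_\epsilon]$ and $\widetilde Q+\ell_n$ differ by an element of $\Lambda$, which is zero because they agree at $\epsilon=0$. So $\Phi(\widetilde Q+\ell_n)$ vanishes along the tangent vector, and the vector is zero. Thus neither $p$ nor $S$ moves. Nor does $K$, since $H^1(\OO_S)=0$.
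\end{Proof}

\section{From surfaces to bundles}

Move the base point of $Y$ to $p$, which still lies over $0\in Z$, and write $E,T$ for $E_p,T_p$. Near $p$, the complexes $R\mathrm{Hom}(E_y,K)$ are represented by a map $\OO_Y\to\OO_Y^m$ in degrees 1 and 2. Its derivative is composition with $\sigma$. By Lemma \ref{rigid} its zero scheme $Y'$ is therefore smooth over $Z$, of relative dimension $\dim P-m=s$.

Over $Y'$ the class $\sigma$ extends, uniquely up to a unit, giving an $f$-family of extensions
\begin{equation}\label{G}
0\to K\to G_y\to E_y\to0.
\end{equation}
It is complete by Lemma \ref{cone}, applied to $\sigma\colon E[-1]\to K$, and the rigidity of $K$. Its Kodaira-Spencer map is injective, because $T_{Y'}$ injects into the deformations of the Fitting support $S+T$. Write $G=G_p$.

Following [JS, \S8], we apply the spherical twist about $\OO$ [ST]. For $n\gg0$ define $A_y$ by
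\begin{equation}\label{A}
0\to A_y\to H^0(G_y(n))\otimes\OO\to G_y(n)\to0.
\end{equation}
It is locally free, as $G_y$ has homological dimension 1. The $A_y$ form an $f$-family, complete by Lemma \ref{cone}. Since the twist is an autoequivalence, $A=A_p$ satisfies $\dim\Ext^1(A,A)=\dim\Ext^1(G,G)=\dim T_{Y'}$. So by Lemma \ref{versal} the miniversal deformation space of $A$ is
$$
(Y',p)\cong(Z\times\C^s,0).
$$
For a stable bundle this is the germ of the moduli space. To prove Theorem \ref{thm} it remains to check stability and indivisibility.

Put $\alpha=\ch_2(E).H$ and $\beta=\ch_2(K).H$, which lie in $\frac12\Z$, and let $h=h^0(G(n))=\rk A$. Riemann-Roch and Lemma \ref{rigid} give
\begin{equation}\label{rr}
a\alpha-e\beta=\chi(E,K)=m-1,\qquad h=\tfrac12(a+e)H^3n^2+(\alpha+\beta)n+\text{const}.
\end{equation}
The next lemma is an analogue, for torsion sheaves, of the stability of syzygy bundles [ELM].

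\begin{Lemma}
For $n\gg0$ the bundle $A$ is slope-stable.
\end{Lemma}

\begin{Proof}
Write $\deg=c_1.H^2$ and $d=\deg G=-\deg A$. We first show that, for $n\gg0$, every subsheaf $G'\subset G$ of degree $0<d'<d$ satisfies
\begin{equation}\label{sub}
h^0(G'(n))<hd'/d.
\end{equation}
Such a $G'$ is supported on just one of $S$ and $T$. In the first case it lies in $K$. In the second it injects into $E$ and is killed by the equation of $T$. Applying the snake lemma to multiplication by that equation on (\ref{G}), it lies in the kernel of $\sigma\colon E\to K(e)|_\Gamma$, which is $E(-a)$. So it is enough to prove (\ref{sub}) for the two sheaves $K$ and $E(-a)$. Comparing Hilbert polynomials, we need $\beta/a$ and $\alpha/e-aH^3$ to be less than $(\alpha+\beta)/(a+e)$. This follows from
$$
0<\frac\alpha e-\frac\beta a=\frac{m-1}{ae}\le\frac{g-1}{ae}=\frac{(a+e)H^3}2<aH^3.
$$

Next fix $j$ with $\OO(j)$ very ample and $jH^3>d$. Let $Q$ be a globally generated torsion free sheaf of degree $q<d$. Its quotients have degree $\ge0$, so $H^0(Q(-j))=0$. The same holds on a general surface in $|\OO(j)|$. Hence $H^0(Q)$ injects into the sections of $Q$ on the intersection of two general such surfaces. There $Q$ is a globally generated bundle of degree $j^2q$, so
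\begin{equation}\label{bound}
h^0(Q)\le\rk Q+j^2q.
\end{equation}

Take $n$ so large that also $h>j^2d$. Suppose that $F\subset A$ is saturated, of rank $0<\rho<h$, with slope at least that of $A$. Let $F'$ be its saturation in the trivial bundle $\OO^h$ of (\ref{A}). Then $Q=\OO^h/F'$ is torsion free and globally generated, of degree $q\ge0$. Also $F'/F$ is a subsheaf $G'(n)\subset G(n)$, of some degree $d'\ge0$. Since $\deg F=-q-d'$, our supposition says that $q+d'\le\rho d/h<d$.

By (\ref{bound}), $h^0(F')\ge\rho-j^2q$, and $H^0(F')$ injects into $H^0(G'(n))$. Thus
$$
(q+d')\frac hd\ \le\ \rho\ \le\ h^0(G'(n))+j^2q.
$$
If $d'>0$ this contradicts (\ref{sub}) and $h>j^2d$. If $d'=0$ then $G'=0$, because $G$ is pure. The inequalities then force $q=0=\rho$, which is again a contradiction.
\end{Proof}

Finally, $c_1(A)=-(a+e)H$, so it is enough to make $h$ coprime to $a+e$. By (\ref{cong}) and the choice of $e$, the integer $2(m-1)$ is coprime to $a+e$. By (\ref{rr}),
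$$
2a(\alpha+\beta)=2(m-1)+2\beta(a+e),
$$
so $2(\alpha+\beta)$ is a unit modulo $a+e$. Increasing $n$ by 2 changes $h$ by this unit modulo $a+e$. So there are arbitrarily large $n$ with $h\equiv1\pmod{a+e}$, and Theorem \ref{thm} is proved.

\medskip\noindent\textbf{Remark.} Suppose $X$ has Picard rank at least 2. By the Hodge index theorem there is a line bundle $L$ with $L.H^2=0$ and $L^2.H<0$. The degree of $A\otimes L^i$ with respect to $H+\epsilon L$ is
$$
hi\,(2\epsilon L^2.H+\epsilon^2L^3)-(a+e)(H^3+\epsilon^2L^2.H),
$$
which vanishes for some real $\epsilon=O(1/i)$ when $i$ is large. Slope-stability is an open condition on the polarisation [GKP, \S3]. So $A\otimes L^i$ is stable of degree zero for a K\"ahler class near $H$. It has the same deformations as $A$, and its rank and first Chern class are still indivisible.

\end{document}
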